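# Weak Symmetries of Geometric Structures and their Regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A geometric structure with structure group $H\subset\mathrm{GL}(n,\mathbb R)$ may be preserved almost everywhere by a map that is only bi-Lipschitz. For an arbitrary connected algebraic group $H$, it is shown that all such maps are smooth precisely when the Lie algebra of $H$ contains no matrix of rank one. In particular, this holds for every such group of finite type. The same condition is equivalent to a Liouville theorem, to the strong compactness of approximate symmetries, and to a linear rigidity estimate. Thus Tartar's compactness conjecture, which is false for general sets of matrices, holds for connected algebraic groups in every dimension.

## 1. Introduction

This article concerns the differentiability that is assumed, usually without comment, when symmetries are studied by Cartan's methods. We use basic facts about $G$-structures [16], representations of reductive Lie algebras, and gradient Young measures [21]. Throughout, $V=\mathbb R^n$ with $n\ge2$, and smooth means $C^\infty$.

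### 1.1 Weak symmetries

By a *connected algebraic group* we mean the identity component $H$, in the usual topology, of a real algebraic subgroup of $\mathrm{GL}(V)$. Its Lie algebra is denoted $\mathfrak h$. An *$H$-structure* on an $n$-manifold $M$ is a smooth principal $H$-subbundle $P$ of the frame bundle.

Blaom [3] describes the local symmetries of a geometric structure as the integral manifolds of a Cartan connection $D$ on a Lie groupoid. He identifies the obstruction to integrating $D$ with the curvature of an infinitesimal connection $\nabla$. A symmetry must be differentiated twice before it can be recognised as an integral manifold, although its definition involves only one derivative. So curvature might fail to obstruct rougher symmetries.

Call a locally bi-Lipschitz homeomorphism $f\colon M\to M'$ a *weak equivalence* of $H$-structures $P$, $P'$ if its tangent map carries $P_m$ to $P'_{f(m)}$ for almost every $m$. For the flat structure on $V$ this is the differential inclusion $Df\in H$. We address the following question:

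> *For which groups $H$ are all weak equivalences, and all limits of approximate equivalences, smooth equivalences?*

### 1.2 Examples

A linear space of matrices is *elliptic* if it contains no matrix of rank one. If $a\otimes\xi\in\mathfrak h$, then
$$f(x)=x+\phi(\xi(x))\,a \tag{1.1}$$
satisfies $Df\in H$ for every $\phi\colon\mathbb R\to\mathbb R$ with small Lipschitz constant. Ellipticity of $\mathfrak h$ is therefore necessary for regularity.

Every Lie algebra of finite type is elliptic. This includes the structure algebras of metric and conformal geometry in any signature (with $n\ge3$ in the conformal case), and many algebras that are not reductive. Elliptic algebras of infinite type include $\mathfrak{gl}(m,\mathbb C)\subset\mathfrak{gl}(2m,\mathbb R)$. Moreover, every linear elliptic system of the form $Du\in S$ is encoded by a unipotent elliptic group, through the maps $(x,y)\mapsto(x,y+u(x))$.

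### 1.3 The main theorem

*Periodic* will mean $\mathbb Z^n$-periodic. Norms of periodic functions, and measures of periodic sets, are taken on the unit cube.

**Theorem 1.1.** *For a connected algebraic group $H\subset\mathrm{GL}(V)$ the following are equivalent:*

1. *$\mathfrak h$ is elliptic.*
2. *No two elements of $H$ differ by a matrix of rank one.*
3. *Every weak equivalence between $H$-structures is smooth.*
4. *Every bi-Lipschitz homeomorphism $f\colon V\to V$ with $Df\in H$ almost everywhere is affine.*
5. *If $K\subset H$ is compact, and uniformly Lipschitz maps $u_k$ on an open subset of $V$ converge locally uniformly to $u$, with $\operatorname{dist}(Du_k,K)\to0$ in $L^1_{\rm loc}$, then $Du_k\to Du$ in $L^2_{\rm loc}$.*
6. *For each nonempty compact $K\subset H$ and each $L$, there is a constant $C$ such that every $L$-Lipschitz map $u\colon V\to V$ with periodic derivative satisfies*
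$$\min_{A\in K}\|Du-A\|_{2}\le C\,\|\operatorname{dist}(Du,K)\|_{2}.$$

The structures in (3) may have arbitrary torsion and curvature.

Neither hypothesis on $H$ can be dropped. Let $R_t$ denote rotation of the plane. The non-algebraic group $\{\operatorname{diag}(e^t,R_t)\}\subset \mathrm{GL}(3,\mathbb R)$ has an elliptic Lie algebra but contains $\operatorname{diag}(e^{2\pi},1,1)$. The area-preserving diagonal and anti-diagonal $2\times2$ matrices form a disconnected algebraic group with elliptic Lie algebra, and (3) fails for it by an example of Kleiner, Müller, Székelyhidi and Xie [15].

Statements (3) and (4) concern bi-Lipschitz maps. We do not treat maps with branch points or unbounded derivatives.

### 1.4 Consequences for Cartan connections

Let $e$, $e'$ be local sections of $P$, $P'$. Call maps $f_k$ *approximate equivalences* if they are uniformly bi-Lipschitz embeddings and the distance from $e'(f_k)^{-1}\,Df_k\,e$ to $H$ tends to zero locally in measure.

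**Corollary 1.2.** *If $H$ is connected algebraic and $\mathfrak h$ is elliptic, then every locally uniform limit of approximate equivalences is a smooth equivalence onto its image.*

Suppose, for instance, that $H$ is reductive and that the first prolongation of $\mathfrak h$ vanishes. Normalising the torsion gives $P$ a principal connection preserved by all smooth symmetries [16]. Together with the solder form, this determines a Cartan connection $D$ on the groupoid $G=(P\times P)/H$ [3, Theorem 1.1]. The one-jet extensions of smooth local symmetries integrate $D$. Combining Corollary 1.2 with [3, Theorem 1.2(1)], we obtain:

**Corollary 1.3.** *In this situation, the one-jet extension of any limit of approximate local symmetries is an integral manifold of $D$. If these extensions fill a neighbourhood of $M$ in $G$, then $\nabla$ is flat.*

### 1.5 Connections to other work

For orthogonal and conformal groups of definite signature, regularity and compactness are classical; see Reshetnyak [23], and [5, 17] for Riemannian manifolds. The rigidity estimate for $\mathrm{SO}(n)$ is due to Friesecke, James and Müller [9], and its conformal analogue to Faraco and Zhong [8]. Iwaniec and Martin [12] and Shachar [25] obtained regularity of conformal maps from identities among minors. The question of which Lie groups have a Liouville property is raised in [1, Section 5.7].

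Tartar conjectured that (2) implies (5) for any compact set of matrices. This fails already for a set of four matrices [21]. Šverák [26] proved it for connected sets of $2\times2$ matrices, and Lamy, Lorent and Peng [18] proved rigidity estimates for closed elliptic curves in that setting. For general nonlinear systems, ellipticity does not make Lipschitz solutions smooth: Müller and Šverák [22] constructed solutions that are nowhere $C^1$. So Theorem 1.1 does not follow from elliptic theory alone.

Two devices used below are borrowed. Pushing a flow forward by a rough map, and studying its generator as a weak infinitesimal symmetry, is familiar from conformal and contact geometry; see Austin [2] and Lelmi [19]. The stopping distance in Section 4.3 is modelled on that of David and Semmes [6]. Borken [4] has characterised the submanifolds of matrices that satisfy optimal rigidity estimates. We give a direct proof of the passage from compactness to the estimate (6), but do not claim that principle as new.

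### 1.6 Minors and the envelope of a group

Our main tool is a linear space attached to a group of matrices, its *envelope*. It records the first-order consequences of all linear inequalities among minors that hold on the group. In Section 2 we show that an elliptic group which is reductive or unipotent has an elliptic envelope.

The generators of rough flows have derivatives in the envelope, and this gives the Liouville theorem (Section 3). The Liouville theorem excludes oscillation at any single scale. A stopping argument then excludes oscillation accumulated over many scales (Section 4). Theorem 1.1 is deduced in Section 5.

## 2. The envelope of a linear group

### 2.1 Minors

Let $\mathcal M$ be the space of functions on $\operatorname{End}V$ spanned by the constants and the minors of all orders. Equivalently, $\mathcal M$ consists of the linear functions of
$$\Lambda(A)=\textstyle\bigoplus_{k=0}^n\Lambda^kA\in\bigoplus_{k=0}^n\operatorname{End}(\Lambda^kV).$$
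We write $dF$ for the derivative of $F$ at the identity $I$.

**Lemma 2.1.** *Let $F\in\mathcal M$, let $u,v$ be $L$-Lipschitz, and let $\chi\in C_c^\infty(V)$. With suprema taken over $\operatorname{supp}\chi$, and $C=C(F,L)$,*
$$\Big|\int\chi\,\big(F(Du)-F(Dv)\big)\Big|\le C\sup|u-v|\int|D\chi|, \tag{2.1}$$
$$\Big|\int\chi\,\big(F(I+Dv)-F(I)-dF(Dv)\big)\Big|\le C\sup|v|\int|D\chi|\,|Dv|. \tag{2.2}$$

*Proof.* For Lipschitz functions $w_1,\dots,w_n$, Stokes' theorem gives
$$\int\chi\,dw_1\wedge dw_2\wedge\dots\wedge dw_n=-\int w_1\,d\chi\wedge dw_2\wedge\dots\wedge dw_n .$$
A minor of $Du$ is such a wedge product, formed from components of $u$ and coordinate functions. To obtain (2.1), replace the components of $u$ by those of $v$ one at a time. For (2.2), note that $F(I+X)-F(I)-dF(X)$ is a combination of minors of $X$ of order at least two. ∎

In particular, minors are weakly continuous along uniformly Lipschitz sequences.

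For a subgroup $\Gamma\subset\mathrm{GL}(V)$, put
$$\mathcal M^+(\Gamma)=\{F\in\mathcal M : F(I)=0,\ F\ge0\text{ on }\Gamma\}.$$
The *envelope* of $\Gamma$ is
$$\operatorname{env}\Gamma=\{X\in\operatorname{End}V : dF(X)=0\text{ for all }F\in\mathcal M^+(\Gamma)\}.$$

### 2.2 Unipotent groups

**Proposition 2.2.** *If $N$ is a connected unipotent group with Lie algebra $\mathfrak n$, then $\operatorname{env}N\subset\mathfrak n$.*

*Proof.* Put $A_s=I+s(A-I)$ and
$$\mathcal L(A)=\int_0^1(A-I)\operatorname{adj}A_s\,ds=\int_0^1\frac{(\det A_s)I-\operatorname{adj}A_s}{s}\,ds .$$
The second expression shows that the entries of $\mathcal L$ lie in $\mathcal M$. The first shows that $d\mathcal L$ is the identity map.

For $A\in N$ we have $\det A_s=1$, so
$$\mathcal L(A)=\int_0^1(A-I)A_s^{-1}\,ds=\log A\in\mathfrak n .$$
Hence $\zeta\circ\mathcal L\in\mathcal M^+(N)$ for every linear form $\zeta$ annihilating $\mathfrak n$. ∎

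### 2.3 Reductive groups

**Theorem 2.3.** *Let $H$ be a connected algebraic group acting completely reducibly on $V$. If $\mathfrak h$ is elliptic, then so is $\operatorname{env}H$.*

We use two classical results about complex Lie subalgebras of $\mathfrak{gl}(m,\mathbb C)$, $m\ge2$.

- **(Cartan; see [11].)** An irreducible subalgebra containing a matrix of rank one has derived algebra $\mathfrak{sl}_m$ or $\mathfrak{sp}_m$.
- **(Dynkin [7]; see [13, 11.6].)** A semisimple subalgebra containing an irreducibly acting $\mathfrak{sl}_2$ is that $\mathfrak{sl}_2$, or $\mathfrak{sl}_m$, or $\mathfrak{sp}_m$ with $m$ even, or $\mathfrak{so}_m$ with $m$ odd, or $\mathfrak g_2\subset\mathfrak{so}_7$.

*Proof.* Suppose $X\in\operatorname{env}H$ has rank one. Let $\mathcal A$ be the linear span of $\Lambda(H)$, an associative algebra, and put
$$\mathfrak g=\{Y\in\operatorname{End}V : d\Lambda(Y)\in\mathcal A\}.$$
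This is a Lie algebra containing $\mathfrak h$. Linear forms annihilating $\mathcal A$ define elements of $\mathcal M^+(H)$, so $X\in\mathfrak g$. By construction:

$(*)$ $\mathfrak g$ preserves every $H$-invariant subspace of $\Lambda^kV_{\mathbb C}$, and commutes with every $H$-endomorphism of such a subspace.

Decompose $V=V_1\oplus\dots\oplus V_r$ into irreducibles. The matrix $X$ preserves each summand. Having rank one, it is nonzero on exactly one of them, say $W=V_1$. Put $m=\dim W$.

**Step 1: the case $m=1$.** Let $\delta_i(A)=\det(A|_{V_i})$, which is positive on $H$. We claim there is a relation $\sum c_i\log\delta_i=0$ on $H$ with $c_1\ne0$.

Otherwise some $Y\in\mathfrak h$ has trace $1$ on $V_1$ and trace $0$ on the other summands. We may take $Y$ central. Since $H$ is algebraic, we may replace $Y$ by its part with real eigenvalues. By Schur's lemma $Y$ is then scalar on each $V_i$, so it has rank one, contrary to hypothesis.

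Now put
$$F=\Big(\prod_{c_j<0}\delta_j\Big)\sum_i|c_i|\,\big(\delta_i^{\operatorname{sgn}c_i}-1\big).$$
This is a combination of products of distinct $\delta_i$, so it extends to an element of $\mathcal M$ formed from principal minors. The inequality $t-1\ge\log t$ gives $F\in\mathcal M^+(H)$. But $dF(X)=c_1\operatorname{tr}X\neq0$, a contradiction. Henceforth $m\ge2$.

**Step 2: the action on $W$.** An $H$-endomorphism of $W$ commutes with $X$, so it has a real eigenvector and is scalar. Thus $W_{\mathbb C}$ is irreducible. By Cartan's theorem, the derived algebra $\mathfrak s$ of $\mathfrak g|_W$ is $\mathfrak{sl}(W)$ or $\mathfrak{sp}(W)$. The elements of $\mathfrak g$ vanishing on $V_2,\dots,V_r$ form an ideal containing $X$. Hence $\mathfrak s$, extended by zero, lies in $\mathfrak g$.

Let $\mathfrak r\subset\mathfrak s$ be the derived algebra of $\mathfrak h|_W$. It is semisimple, and $\mathfrak h|_W\subset\mathfrak r\oplus\mathbb RI$.

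We show that $\mathfrak r\ne\mathfrak s$. Otherwise some simple ideal $\mathfrak h_1\subset\mathfrak h$ restricts isomorphically onto $\mathfrak s$. Let $e_a,e^a$ be bases of $\mathfrak h_1$ dual under the Killing form. For $i>1$ the operator $\sum_a e_a|_W\otimes e^a|_{V_i}$ on $W\otimes V_i\subset\Lambda^2V$ commutes with $H$. By $(*)$,
$$\sum_a[Y,e_a|_W]\otimes e^a|_{V_i}=0\qquad(Y\in\mathfrak s).$$
As $\mathfrak s$ has trivial centre, $\mathfrak h_1$ acts trivially on $V_i$. So $\mathfrak h$ contains $\mathfrak s$ extended by zero, and is not elliptic.

**Step 3: two possibilities remain.** Choose Borel subalgebras $\mathfrak b\subset\mathfrak b'$ of $\mathfrak r_{\mathbb C}\subset\mathfrak s_{\mathbb C}$. Let $U\subset W_{\mathbb C}$ be a $\mathfrak b$-stable subspace of dimension $k$. The line $\Lambda^kU$ generates an irreducible $\mathfrak r_{\mathbb C}$-module, which is $\mathfrak s$-invariant by $(*)$. Its $\mathfrak b'$-stable line must be its unique $\mathfrak b$-stable line $\Lambda^kU$. So $U$ is $\mathfrak b'$-stable. Since $\mathfrak b'$ has just one stable subspace in each dimension, the same is true of $\mathfrak b$.

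Let $\mathfrak t\subset\mathfrak b$ be a Cartan subalgebra, and let $h\in\mathfrak t$ take the value $2$ on every simple root. Then $h$ is the semisimple element of a principal $\mathfrak{sl}_2$. Let $W_j$ be its eigenspaces.

For any $\mathfrak t$-stable line $l\subset W_j$, the subspace $l\oplus\bigoplus_{i>j}W_i$ is $\mathfrak b$-stable. Hence $\dim W_j\le1$. The eigenvalues all have the same parity, because $W_{\mathbb C}$ is irreducible. So the principal $\mathfrak{sl}_2$ acts irreducibly, and Dynkin's theorem applies.

If $m$ is odd, it follows that $\mathfrak r$ preserves a nondegenerate symmetric form. This form is unique up to scale, and so may be taken real.

If $m$ is even, then $m\ge4$ and $\mathfrak r_{\mathbb C}$ is $\mathfrak{sp}_m$ or $\mathfrak{sl}_2$. In either case $\Lambda^2W_{\mathbb C}$ is reducible, so $(*)$ forces $\mathfrak s=\mathfrak{sp}(W)$, and hence $\mathfrak r_{\mathbb C}=\mathfrak{sl}_2$. Now $\Lambda^2W_{\mathbb C}$ has two irreducible summands under $\mathfrak s$ and $m/2$ under $\mathfrak{sl}_2$, so $m=4$. The corresponding representation of $\mathfrak{su}_2$ is not real, so $\mathfrak r=\mathfrak{sl}_2(\mathbb R)$.

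We are left with the following cases:

- (a) $m\ge3$, and $H|_W$ consists of conformal transformations of a form $\langle\,,\rangle$ of signature $(p,q)$.
- (b) $W=S^3\mathbb R^2$, $\mathfrak s=\mathfrak{sp}(W)$, and $H|_W\subset\mathbb R_+\cdot\mathrm{SL}_2(\mathbb R)$.

We exclude them by inequalities among the minors of the $W$-block. From now on $A$ denotes that block, and $X=a\otimes\xi\in\operatorname{End}W$.

**Step 4: case (a).** Suppose first that the form is definite. For $S$ symmetric and traceless, of operator norm at most one, put
$$F(A)=\det A-\operatorname{tr}\big((I+S)A\big)+m-1 .$$
If $A=\lambda R$ with $\lambda>0$ and $R\in\mathrm{SO}(m)$, then $F(A)\ge\lambda^m-m\lambda+m-1\ge0$. Hence $\operatorname{tr}(SX)=-dF(X)=0$. So the symmetric part of $X$ is scalar, which is impossible for a matrix of rank one when $m\ge3$.

Suppose next that $p,q\ge1$, and let $v\ne0$ be null. Choose positive orthonormal vectors $e_2,\dots,e_p$ orthogonal to $v$, and put
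$$w=v\wedge e_2\wedge\dots\wedge e_p,\qquad F(A)=\langle(\Lambda^pA)w,w\rangle .$$
Then $F(I)=0$. Two positive definite $p$-planes always pair nondegenerately. Since $H$ is connected, it follows that $\langle(\Lambda^pA)w',w'\rangle>0$ whenever $A\in H|_W$ and $w'$ represents a positive definite plane. As $w$ is a limit of such $w'$, we have $F\in\mathcal M^+(H)$.

Therefore
$$0=dF(X)=\langle Xv,v\rangle=\xi(v)\langle a,v\rangle .$$
This places the null cone in a union of two hyperplanes, which is impossible when $m\ge3$.

**Step 5: case (b).** Here $\Lambda^2W=\mathbb R\oplus U$ with $U\cong S^4\mathbb R^2$, and $H$ preserves the cone $\mathcal C=\{v^4 : 0\ne v\in\mathbb R^2\}$. The eigenvalues of an element of $\mathfrak s\oplus\mathbb RI$ are symmetric about their mean. So $X$ is nilpotent and lies in $\mathfrak s$. It acts on $U$ by an operator $T\neq0$ with $T^2=0$.

A binary quartic $q$ defines a linear form $\hat q$ on $U$ with $\hat q(v^4)=q(v)$; extend it by zero to $\Lambda^2W$. If $q\ge0$ and $q(v)=0$, then $A\mapsto\hat q((\Lambda^2A)v^4)$ lies in $\mathcal M^+(H)$. Hence $\hat q(Tv^4)=0$.

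Such $q$ span the quartics with a double root at $v$. Consequently $Tv^4$ lies in $v^3\cdot\mathbb R^2$, the tangent plane of $\mathcal C$ at $v^4$. So the flow $I+tT$ preserves $\mathcal C$. But $\mathcal C$ contains no complete affine line. Thus $Tv^4=0$ for every $v$, contradicting $T\neq0$. ∎

### 2.4 The Levi decomposition

An arbitrary connected algebraic group is a semidirect product $H=H_0\ltimes N$, where $H_0$ is connected algebraic and completely reducible, and $N$ is connected unipotent [20]. Choose $H_0$-invariant complements in the flag of common kernels of $\mathfrak n,\mathfrak n^2,\dots$. This gives a decomposition
$$V=W_1\oplus\dots\oplus W_l$$
in which $H$ is block upper triangular, $H_0$ is block diagonal, and $N$ has identity diagonal blocks. Write $A_0$ for the block diagonal part of a matrix $A$.

For $s>0$, let $\tau_s$ act on $W_i$ by $s^{-i}$. If $A$ is block upper triangular, then $\tau_sA\tau_s^{-1}$ is a polynomial in $s$ with constant term $A_0$.

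If $\mathfrak h$ is elliptic, then $\operatorname{env}H_0$ and $\operatorname{env}N$ are both elliptic, by Theorem 2.3 and Proposition 2.2.

## 3. A Liouville theorem

### 3.1 Conjugated translations

We begin with the linear case.

**Lemma 3.1.** *If $S\subset\operatorname{End}W$ is elliptic and $Y\colon W\to W$ is bounded, with $DY\in S$ in the sense of distributions, then $Y$ is constant.*

*Proof.* The Fourier transform satisfies $\hat Y\otimes\xi\in S$, so it is supported at the origin. Hence $Y$ is a bounded polynomial. ∎

Let $f$ be a bi-Lipschitz homeomorphism of $V$ and fix $z\in V$. Define a flow and a bounded vector field by
$$g_t(y)=f\big(f^{-1}(y)+tz\big),\qquad Y=(\partial_zf)\circ f^{-1}.$$
With $x=f^{-1}(y)$, we have almost everywhere
$$Dg_t(y)=Df(x+tz)\,Df(x)^{-1},\qquad g_t(y)=y+\int_0^tY(g_sy)\,ds. \tag{3.1}$$

**Lemma 3.2.** *Let $\Gamma\subset\mathrm{GL}(V)$ be a subgroup. If $Dg_t\in\Gamma$ almost everywhere for every $t$, then $DY\in\operatorname{env}\Gamma$ in the sense of distributions.*

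*Proof.* Put $v_t=g_t-\mathrm{id}$. These maps are uniformly Lipschitz, and $|v_t|\le C|t|$. Since translation is continuous in $L^1_{\rm loc}$, we have $Dv_t\to0$ and $v_t/t\to Y$ in $L^1_{\rm loc}$ as $t\to0$.

For $F\in\mathcal M^+(\Gamma)$ and $\chi\ge0$, estimate (2.2) gives
$$0\le\int\chi\,F(Dg_t)=\int\chi\,dF(Dv_t)+o(t)=t\,\langle dF(DY),\chi\rangle+o(t).$$
As $t$ may have either sign, $dF(DY)=0$. ∎

### 3.2 Entire solutions

**Proposition 3.3.** *Let $\Gamma$ be a subgroup with elliptic envelope, or a connected algebraic group with elliptic Lie algebra. Then every bi-Lipschitz homeomorphism $f$ of $V$ with $Df\in\Gamma$ almost everywhere is affine.*

*Proof.* It suffices to show that $Y$ is constant for each $z$. In the first case this follows from Lemmas 3.2 and 3.1.

In the second case write $\Gamma=H_0\ltimes N$, as in Section 2.4. Since $Dg_t$ is block triangular, the component $Y_i\in W_i$ depends only on $y_i,\dots,y_l$. Put $b_i=D_{y_i}Y_i$.

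Given $F\in\mathcal M^+(H_0)$, let $F_0(A)$ be the coefficient of $s^0$ in the Laurent polynomial $F(\tau_sA\tau_s^{-1})$. Then $F_0\in\mathcal M$, and $F_0(A)=F(A_0)$ for triangular $A$. So $F_0\in\mathcal M^+(\Gamma)$, and Lemma 3.2 gives
$$\operatorname{diag}(b_1,\dots,b_l)\in\operatorname{env}H_0. \tag{3.2}$$

We show by induction that every $b_i$ vanishes. Suppose $b_j=0$ for $j<i$. For $h\in W_i$, put $Y'=Y_i(\,\cdot+h)-Y_i$. The $b_j$ with $j>i$ are invariant under translation by $h$. So (3.2) gives
$$D_{y_i}Y'\in\operatorname{env}H_0\cap\operatorname{End}W_i,$$
and this space is elliptic. After mollifying, Lemma 3.1 on each slice parallel to $W_i$ shows that $Y'$ is independent of $y_i$. Thus $Y_i$ is affine in $y_i$. It is also bounded, so $b_i=0$.

Now $Y_i$ depends only on $y_{i+1},\dots,y_l$. By (3.1), the diagonal blocks of $Dg_t$ are identities, so $Dg_t\in N$. Applying Lemma 3.2 to $N$, and then Lemma 3.1, we find that $Y$ is constant. ∎

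## 4. Gradient Young measures on groups

### 4.1 Preliminaries

A *gradient Young measure* will mean a compactly supported probability measure $\nu$ on $\operatorname{End}V$ that satisfies Jensen's inequality for all quasiconvex functions. Its barycentre is denoted $\bar\nu$. We use the following facts [14, 21].

- **(Y1)** The gradient Young measures are exactly the weak limits of the distributions of $Du_k$ on the unit cube, where the $u_k$ are uniformly Lipschitz with periodic derivative. One may require $Du_k$ to have mean $\bar\nu$.
- **(Y2)** The class is invariant under multiplication on either side by invertible matrices. It is closed under weak limits with supports in a fixed compact set. Its members satisfy $\int\Lambda\,d\nu=\Lambda(\bar\nu)$.
- **(Y3)** Suppose uniformly Lipschitz maps $u_k$ converge locally uniformly to $u$. Then a subsequence of $Du_k$ generates a Young measure $(\nu_x)$, and almost every $\nu_x$ is a gradient Young measure with barycentre $Du(x)$. If almost all $\nu_x$ are Dirac masses, the subsequence converges in $L^2_{\rm loc}$.

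We also use Korn's inequality. If $\pi$ is a linear map on $\operatorname{End}V$ with elliptic kernel, Parseval's identity gives
$$\|D\phi\|_2\le C\|\pi D\phi\|_2\qquad\text{for periodic }\phi. \tag{4.1}$$

Fix a smooth, even probability density $\rho$ supported in the unit ball. Put $\rho_s=s^{-n}\rho(\cdot/s)$.

### 4.2 Flatness at all scales

Define
$$\beta_u(x,r)=\frac1r\,\inf_{\ell\text{ affine}}\ \sup_{B(x,r)}|u-\ell| .$$

**Lemma 4.1.** *Let $K$ be a compact set of matrices with positive determinant. Assume:*

*$(\dagger)$ a bi-Lipschitz homeomorphism of $V$ is affine whenever it is a locally uniform limit of uniformly Lipschitz maps $v_k$ with $\operatorname{dist}(Dv_k,K)\to0$ in $L^1_{\rm loc}$.*

*Let $u_k$ be $L$-Lipschitz with periodic derivative, and let $\eta_k\to0$. Let $E_k$ be the set of $x$ such that $\operatorname{dist}(Du_k,K)^2$ has mean at most $\eta_k$ on every ball centred at $x$. Then*
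$$\sup\{\beta_{u_k}(x,r) : x\in E_k,\ r>0\}\to0 .$$

*Proof.* Suppose not. Then for any sufficiently small $\delta>0$ there are, along a subsequence, points $x_k\in E_k$ at which $\beta_{u_k}(x_k,\cdot)$ exceeds $\delta$. This function is continuous and tends to zero at infinity. Let $r_k$ be the largest radius at which it equals $\delta$.

A subsequence of the maps $r_k^{-1}\big(u_k(x_k+r_k\,\cdot)-u_k(x_k)\big)$ converges to an $L$-Lipschitz map $v$ with
$$\beta_v(0,1)=\delta,\qquad\beta_v(0,R)\le\delta\quad(R\ge1).$$
By weak continuity of minors, $\det Dv\ge c:=\min_K\det$. So $v$ is quasiregular. By Reshetnyak's theorem [23, 24] it is open and discrete, with positive local degree at every point.

For $R\ge1$ choose an affine map $\ell$ with $|v-\ell|\le\delta R$ on $B(0,R)$. Then $D\ell$ is bounded, and $\det D\ell\ge c-C\delta$ by (2.1). If $\delta$ is small in terms of $n$, $L$ and $c$, it follows that
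$$|\ell(x')-v(x)|>\delta R\qquad(|x|\le R/2,\ |x'|=R).$$
So $v$ and $\ell$ have the same degree on $B(0,R)$ over $v(x)$, and this degree is at most one. Therefore $v$ is injective on $B(0,R/2)$.

As $R$ is arbitrary, $v$ is an injective quasiregular map of $V$, hence a quasiconformal homeomorphism onto $V$. Its inverse is a Sobolev map with bounded derivative, so $v$ is bi-Lipschitz. By $(\dagger)$ it is affine, contradicting $\beta_v(0,1)=\delta$. ∎

### 4.3 Groups with elliptic envelope

**Proposition 4.2.** *Let $\Gamma$ be a group of matrices with positive determinant whose envelope is elliptic. Then every gradient Young measure $\nu$ supported in $\Gamma$ is a Dirac mass.*

*Proof.* **Step 1: reduction to linear relations among minors.** Let $\mu$ be the image of the probability measure
$$\frac{\det A'}{\det\bar\nu}\,d\nu(A)\,d\nu(A')$$
under $(A,A')\mapsto AA'^{-1}$. The entries of $(\det A')\Lambda(A'^{-1})$ are, up to sign, minors of $A'$. So (Y2) gives $\int\Lambda\,d\mu=\Lambda(I)$. The same then holds for all convolution powers of $\mu$.

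Each $F\in\mathcal M^+(\Gamma)$ therefore has integral zero against these powers, and vanishes on their supports. Since $\operatorname{supp}\mu$ is closed under inversion, $F$ vanishes on the group $\Gamma_0$ that it generates.

Let $\mathcal A$ be the unital algebra spanned by $\Lambda(\Gamma_0)$, and put $\Phi(A)=\Lambda(A)\bmod\mathcal A$. Then $\Gamma_1=\{A\in\mathrm{GL}(V) : \Phi(A)=0\}$ is a group. Every $F\in\mathcal M^+(\Gamma)$ is a linear function of $\Phi$, so
$$\operatorname{env}\Gamma_1\subset\ker d\Phi\subset\operatorname{env}\Gamma .$$
All three spaces are thus elliptic.

After a right translation, $\nu$ is supported in $\Gamma_0\subset\Gamma_1$. Then $\bar\nu\in\Gamma_1$ by (Y2). After a second translation we may assume
$$K:=\operatorname{supp}\nu\subset\Gamma_1,\qquad\bar\nu=I .$$
Weak continuity of $\Phi$ and Proposition 3.3 show that $K$ satisfies $(\dagger)$.

**Step 2: a stopped map.** Take $u_k$ as in (Y1), with $u_k-\mathrm{id}$ periodic. Define $E_k$ as in Lemma 4.1, with $\eta_k=\|\operatorname{dist}(Du_k,K)\|_2+1/k$. By the maximal inequality, the measure of the complement of $E_k$ tends to zero.

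Write $u=u_k$ and $u^s=u*\rho_s$. Below, $o(1)$ refers to $k\to\infty$ and is uniform in all points and scales.

Let $x\in E_k$ and $s>0$. By Lemma 4.1, $u$ is within $o(1)s$ of an affine map $\ell$ on $B(x,3s)$. Mollification fixes affine maps, and (2.1) gives $\Phi(D\ell)=o(1)$. Hence, for $|y-x|\le2s$,
$$Du^s(y)=Du^{3s}(x)+o(1),\qquad\partial_su^s(y)=o(1),\qquad\Phi\big(Du^{3s}(x)\big)=o(1). \tag{4.2}$$

Fix a small $\lambda>0$. Call $(x,r)$ *good* if $x\in E_k$, $r>0$, and $|Du^s(x)-I|\le\lambda$ for all $s\ge r$. For $x\in E_k$ this holds whenever $r$ is large. Put
$$d(y)=\inf\{|x-y|+r : (x,r)\text{ good}\},\qquad w(y)=\int u\big(y-d(y)z\big)\rho(z)\,dz .$$
The function $d$ is periodic and $1$-Lipschitz. So $w$ is Lipschitz and $w-\mathrm{id}$ is periodic. We claim that, almost everywhere,
$$|Dw-I|\le\lambda+o(1),\qquad\Phi(Dw)=o(1). \tag{4.3}$$

Suppose $s=d(y)>0$ and $d$ is differentiable at $y$. Choose a good pair with $|x-y|+r\le2s$. Then
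$$Dw(y)=Du^s(y)+\partial_su^s(y)\otimes Dd(y)=Du^{3s}(x)+o(1),$$
and (4.3) follows from (4.2).

On the set $\{d=0\}$ we have $w=u$. So at almost every $y$ in this set, $u$ is differentiable and $Dw(y)=Du(y)$. Choose good pairs with $s_j=|x_j-y|+r_j\to0$. Then $Du^{3s_j}(x_j)\to Du(y)$, and (4.3) follows again.

Now $|d\Phi(X)|\le|\Phi(I+X)|+C|X|^2$ for $|X|\le1$. By (4.1) and (4.3),
$$\|Dw-I\|_2\le C\lambda\|Dw-I\|_2+o(1),$$
with $C$ independent of $\lambda$. So if $\lambda$ is small enough,
$$\|Dw-I\|_2\to0. \tag{4.4}$$

**Step 3: few points are stopped.** Call $x\in E_k$ *stopped* if $|Du^s(x)-I|>\lambda$ for some $s$. For such $x$, let $r$ be the largest scale with $|Du^r(x)-I|=\lambda$.

Then $(x,r)$ is good, so $d\le2r$ on $B(x,r)$. Comparing with an affine map on $B(x,3r)$, we find $|w-u|\le o(1)r$ on $B(x,r)$. Hence
$$|(Dw*\rho_r)(x)-I|\ge\lambda-o(1).$$
By (4.4) and the maximal inequality, the measure of the set of stopped points tends to zero.

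At almost every other point of $E_k$ we have $|Du-I|\le\lambda$. So $\nu$ is supported within distance $\lambda$ of $I$. As $\lambda$ may be arbitrarily small, $\nu=\delta_I$. ∎

### 4.4 Arbitrary elliptic groups

**Theorem 4.3.** *If $H$ is connected algebraic and $\mathfrak h$ is elliptic, then every gradient Young measure $\nu$ supported in $H$ is a Dirac mass.*

*Proof.* Use the notation of Section 2.4. As $s\to0$, the measures $\tau_s\nu\tau_s^{-1}$ have uniformly bounded supports, and converge to the image $\nu_0$ of $\nu$ under $A\mapsto A_0$. By (Y2), $\nu_0$ is a gradient Young measure. It is supported in $H_0$, so it is a Dirac mass by Proposition 4.2.

A translate of $\nu$ is therefore supported in $N$. A second application of Proposition 4.2 completes the proof. ∎

## 5. Proof of Theorem 1.1

### 5.1 The necessity of ellipticity

Suppose $X=a\otimes\xi\in\mathfrak h$ is nonzero. After scaling $X$, the set $K=\{I+X,I-X\}$ lies in $\exp(\mathbb RX)\subset H$. So (2) fails.

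Let $\phi$ be a $1$-periodic function with slopes $\pm1$. The map (1.1) violates (3) and (4). Choose rational covectors $\xi_k\to\xi$, and integers $j_k\to\infty$ with $j_k\xi_k$ integral. The maps $x+j_k^{-1}\phi(j_k\xi_k(x))a$ violate (5) and (6).

From now on we assume (1).

### 5.2 Proof of (2), (4) and (5)

Statement (4) is Proposition 3.3. Statement (5) follows from Theorem 4.3 and (Y3).

If $A$ and $A+a\otimes\xi$ are distinct elements of $H$, then both have positive determinant. So $x\mapsto Ax+\max(\xi(x),0)\,a$ is a bi-Lipschitz homeomorphism violating (4). This proves (2).

### 5.3 Proof that weak equivalences are smooth

Work in local coordinates, with smooth local sections $e$, $e'$ of the two structures. Since $H$ is closed in $\mathrm{GL}(V)$, the matrix $e'(f(x))^{-1}Df(x)e(x)$ lies almost everywhere in a compact set $K\subset H$.

Write $\|\cdot\|_B$ for the root mean square over a ball $B$. Let $\operatorname{osc}_B$ be the root mean square deviation from the mean over $B$. Put
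$$\omega(x,r)=\sup\{\operatorname{osc}_BDf : B\subset B(x,r)\}.$$

**Step 1: $\omega(x,r)\to0$ as $r\to0$, locally uniformly in $x$.** Otherwise there are balls $B(x_k,r_k)$, with $x_k\to x_0$ and $r_k\to0$, on which the oscillation stays away from zero. Put
$$u_k(x)=r_k^{-1}\,e'(f(x_0))^{-1}\big(f(x_k+r_ke(x_0)x)-f(x_k)\big).$$
A subsequence converges to a bi-Lipschitz homeomorphism $u$ of $V$, and $\operatorname{dist}(Du_k,K)\to0$ in $L^\infty_{\rm loc}$. By (5), the derivatives converge in $L^2_{\rm loc}$ and $Du\in K$. By (4), $Du$ is constant, a contradiction.

**Step 2: $Df$ is Hölder continuous.** Let $\pi$ be an orthogonal projection of $\operatorname{End}V$ with elliptic kernel. For $v\in W^{1,2}(B)$ and $0<\sigma\le\frac12$,
$$\operatorname{osc}_{\sigma B}Dv\le C\sigma\|Dv\|_B+C\sigma^{-n/2}\|\pi Dv\|_B. \tag{5.1}$$
To see this, solve $\operatorname{div}\pi Dv_1=\operatorname{div}\pi Dv$ with $v_1\in W^{1,2}_0(B)$. By Plancherel's theorem the problem is coercive, and $\|Dv_1\|_B\le C\|\pi Dv\|_B$. Then apply the interior estimates for constant coefficient systems [10, Chapter III] to $v-v_1$. The constant is uniform over compact families of such projections.

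Let $\theta\le\frac14$, and consider any ball contained in $B(x,\theta r)$. It has the form $2\theta B$ with $B\subset B(x,r)$. Write $\omega=\omega(x,r)$. Choose $x'\in B$ at which the inclusion in $K$ holds and $A=Df(x')$ is within $2\omega$ of the mean of $Df$ over $B$.

Let the kernel of $\pi$ be the tangent space at $A$ to the submanifold $e'(f(x'))\,H\,e(x')^{-1}$. This space is elliptic. Taylor's formula gives
$$|\pi(Df-A)|\le C\big(|Df-A|^2+r\big)\quad\text{on }B .$$
By the John–Nirenberg inequality, $\|\pi(Df-A)\|_B\le C(\omega^2+r)$. Applying (5.1) to $v(y)=f(y)-Ay$, we obtain
$$\omega(x,\theta r)\le C\theta\,\omega+C\theta^{-n/2}(\omega^2+r).$$

Fix $\theta$ with $C\theta\le\frac14$. By Step 1, for all small $r$ we have
$$\omega(x,\theta r)\le\tfrac12\omega(x,r)+C'r .$$
Iteration gives $\omega(x,r)\le C''r^\alpha$ for some $\alpha\in(0,1)$. By Campanato's criterion, $f\in C^{1,\alpha}$.

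**Step 3: higher regularity.** Near any point, $f$ now solves an equation $\Psi(x,f,Df)=0$. Here $\Psi$ is smooth, and its derivative in the last argument has elliptic kernel.

A difference quotient $v$ of $f$ therefore satisfies a linear equation $p(x)Dv=q(x)$. The coefficients $p$, $q$ are bounded in $C^\alpha$, and $|p(a\otimes\xi)|\ge c|a||\xi|$. So the system
$$\operatorname{div}(p^{\mathsf T}p\,Dv)=\operatorname{div}(p^{\mathsf T}q)$$
satisfies the Legendre–Hadamard condition. Schauder's estimates [10, Chapter III] give $f\in C^{2,\alpha}$, and by induction $f$ is smooth. This proves (3).

### 5.4 Proof of the rigidity estimate

Suppose (6) fails. Then there are $L$-Lipschitz maps $u_k$ with periodic derivative that violate the estimate with $C=k$. Let $\bar A_k$ be the mean of $Du_k$, and let $A_k\in K$ be nearest to $\bar A_k$. Put
$$\varphi_k=|Du_k-A_k|,\qquad e_k=\|\varphi_k\|_2,\qquad d_k=\|\operatorname{dist}(Du_k,K)\|_2<e_k/k .$$
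Then $d_k\to0$. By (Y1) and Theorem 4.3, also $e_k\to0$.

Let $\pi_k$ be the orthogonal projection with kernel $\mathfrak hA_k$. For bounded $X$ we have
$$|\pi_k(X-A_k)|\le C\big(|X-A_k|^2+\operatorname{dist}(X,K)\big).$$
Moreover $e_k\le2\|Du_k-\bar A_k\|_2+d_k$. Since subtracting the mean does not increase the $L^2$ norm, (4.1) gives
$$e_k\le C\big(d_k+\|\varphi_k\|_4^2\big). \tag{5.2}$$

Fix $\lambda>0$. We claim that the set $\{\varphi_k>\lambda\}$ has measure $o(e_k^2)$.

Define $E_k$ as in Lemma 4.1, with $\eta_k=1/k$. Its complement has measure at most $Ckd_k^2\le Ce_k^2/k$. By (5) and (4), $K$ satisfies $(\dagger)$. So by Lemma 4.1, every limit of rescalings of $u_k$ about points of $E_k$ is affine. By (5), the derivatives of these rescalings converge strongly. Hence
$$\sigma_k:=\sup\{\operatorname{osc}_{B(x,r)}Du_k : x\in E_k,\ r>0\}\to0 .$$

Let $k$ be large, so that $\varphi_k$ has mean less than $\lambda/2$ on every unit ball. Almost every $x\in E_k$ with $\varphi_k(x)>\lambda$ is then the centre of a ball $B$, of radius at most one, on which $\varphi_k$ has mean exactly $\lambda/2$. By the inequalities of Chebyshev and Jensen,
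$$|B\cap\{\varphi_k>\lambda\}|\le C\sigma_k\lambda^{-1}|B|\le C\sigma_k\lambda^{-3}\int_B\varphi_k^2 .$$
The claim follows from Besicovitch's covering theorem.

As $\varphi_k$ is bounded, the claim gives $\|\varphi_k\|_4^4\le(\lambda^2+o(1))e_k^2$. Then (5.2) yields
$$e_k\le C\big(\lambda+o(1)\big)e_k .$$
Since $e_k>0$, this is impossible for small $\lambda$. This proves (6) and completes the proof of Theorem 1.1. ∎

### 5.5 Proof of Corollary 1.2

The limit $f$ is a bi-Lipschitz open embedding. In local coordinates, let $(\nu_x)$ be a Young measure generated by a subsequence of $Df_k$. Almost every $\nu_x$ is a gradient Young measure supported in $e'(f(x))\,H\,e(x)^{-1}$. By (Y2) and Theorem 4.3 it is a Dirac mass, necessarily at $Df(x)$. So $f$ is a weak equivalence onto its image, and Theorem 1.1(3) applies. ∎

## References

[1] Arroyo-Rabasa A., New projection and Korn estimates for a class of constant-rank operators on domains, arXiv:2109.14602.

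[2] Austin A.D., The contact mappings of a flat $(2,3,5)$-distribution, arXiv:2006.03464.

[3] Blaom A.D., Cartan connections on Lie groupoids and their integrability, *SIGMA* **12** (2016), 114, arXiv:1605.04365.

[4] Borken M., A characterization of submanifolds of $\mathbb R^{m\times n}$ satisfying optimal rigidity estimates, arXiv:2609.13218.

[5] Calabi E., Hartman P., On the smoothness of isometries, *Duke Math. J.* **37** (1970), 741–750.

[6] David G., Semmes S., Singular integrals and rectifiable sets in $\mathbb R^n$, *Astérisque* **193** (1991).

[7] Dynkin E.B., Maximal subgroups of the classical groups, *Amer. Math. Soc. Transl. (2)* **6** (1957), 245–378.

[8] Faraco D., Zhong X., Geometric rigidity of conformal matrices, *Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)* **4** (2005), 557–585.

[9] Friesecke G., James R.D., Müller S., A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, *Comm. Pure Appl. Math.* **55** (2002), 1461–1506.

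[10] Giaquinta M., Multiple integrals in the calculus of variations and nonlinear elliptic systems, Princeton University Press, 1983.

[11] Guillemin V., Quillen D., Sternberg S., The classification of the irreducible complex algebras of infinite type, *J. Analyse Math.* **18** (1967), 107–112.

[12] Iwaniec T., Martin G., Quasiregular mappings in even dimensions, *Acta Math.* **170** (1993), 29–81.

[13] Katz N.M., Gauss sums, Kloosterman sums, and monodromy groups, Princeton University Press, 1988.

[14] Kinderlehrer D., Pedregal P., Characterizations of Young measures generated by gradients, *Arch. Rational Mech. Anal.* **115** (1991), 329–365.

[15] Kleiner B., Müller S., Székelyhidi L. Jr., Xie X., Sobolev mappings of Euclidean space and product structure, arXiv:2603.05979.

[16] Kobayashi S., Transformation groups in differential geometry, Springer, 1972.

[17] Kupferman R., Maor C., Shachar A., Reshetnyak rigidity for Riemannian manifolds, arXiv:1701.08892.

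[18] Lamy X., Lorent A., Peng G., Quantitative rigidity of differential inclusions in two dimensions, arXiv:2208.08526.

[19] Lelmi J., On the smoothness of $C^1$-contact maps in $C^\infty$-rigid Carnot groups, arXiv:2006.06772.

[20] Mostow G.D., Fully reducible subgroups of algebraic groups, *Amer. J. Math.* **78** (1956), 200–221.

[21] Müller S., Variational models for microstructure and phase transitions, in *Lecture Notes in Math.*, Vol. 1713, Springer, 1999, 85–210.

[22] Müller S., Šverák V., Convex integration for Lipschitz mappings and counterexamples to regularity, *Ann. of Math.* **157** (2003), 715–742.

[23] Reshetnyak Yu.G., Space mappings with bounded distortion, Amer. Math. Soc., 1989.

[24] Rickman S., Quasiregular mappings, Springer, 1993.

[25] Shachar A., Regularity via minors and applications to conformal maps, arXiv:1805.07125.

[26] Šverák V., On Tartar's conjecture, *Ann. Inst. H. Poincaré Anal. Non Linéaire* **10** (1993), 405–412.
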